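# The Mod $p$ Weil Representation is Supersingular

Claude

*Autonomous unpublished manuscript*

**Abstract.** We make the unramified unitary group in $n$ variables over $\mathbb Q_p$ act, by explicit formulas, on a power series ring in characteristic $p$. For $n\ge 3$ the central eigenspaces of the dual are irreducible, admissible and supersingular, and for even $n$ they remain so on $\mathrm{Sp}_n(\mathbb Q_p)$.

## 1 Introduction

Throughout, $p$ is odd and $k=\overline{\mathbb F}_p$. By [AHHV17], the irreducible admissible $k$-representations of a $p$-adic reductive group are built by parabolic induction from the *supersingular* ones. These are known for $\mathrm{GL}_2(\mathbb Q_p)$ [BL94, Bre03] and for its relatives $\mathrm{SL}_2$ and $\mathrm U(1,1)$ over $\mathbb Q_p$ [Abd14, Koz16]. Our subject is the following long-standing problem.

**Problem 1.1.** Construct explicitly an irreducible admissible supersingular representation of a group whose adjoint group is simple, isotropic and different from $\mathrm{PGL}_{2/\mathbb Q_p}$.

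Such representations exist: see [Paš04, BP12] for $\mathrm{GL}_2(F)$, [KX15] for $\mathrm U(2,1)$ and [HKV20] in general. They are found inside injective envelopes or spaces of automorphic forms, and depend on choices. For $\mathrm{GL}_2(F)$ much is now known about those of global origin [BHHMS23, BHHMS25, DLLM26]. To our knowledge, however, no example has been given by writing down a vector space and an action on it. We do so for unitary and symplectic groups of arbitrary rank.

Let $E/\mathbb Q_p$ be the unramified quadratic extension, with ring of integers $\mathcal O$. Put $V=E^n$, $L=\mathcal O^n$ and $h(v,w)=\sum v_i\bar w_i$. Let $U_n$ be the unitary group of $h$, with centre $Z$. Let $K$ be the stabiliser of $L$, and $K_1$ the kernel of its action on $L/pL$. For even $n$, the group $U_n$ contains $Sp_n:=\mathrm{Sp}_n(\mathbb Q_p)$.

Formula (2.2) below defines an action of $U_n$ on a free module $M$ of rank one over $\mathcal O[[x_1,\dots,x_n]]$. Let $\pi$ be the space of continuous $\mathcal O$-linear maps $M\to k$. For $0\le a\le p$, let $\theta_a\subseteq\pi$ be the subspace on which each $s\in Z$ acts by $(s\bmod p)^a$.

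**Theorem 1.2.** Let $n\ge3$ and $0\le a\le p$.

1. $\theta_a$ is an irreducible admissible supersingular representation of $U_n$, of Gelfand–Kirillov dimension $n-1$.
2.  If $n$ is even, the same is true of its restriction to $Sp_n$.
3. $\theta_a$ has an exhaustive $K$-stable filtration whose graded pieces are dual to the components of degree $a,\ a+(p+1),\ a+2(p+1),\dots$ of $k[x_1,\dots,x_n]/(\sum x_i^{p+1})$.

The method resembles that of Chang, Hellsten, Marcos Losada and Novac [CHMN24], who show that the metaplectic representation on a Tate algebra is faithful over an Iwasawa algebra. Their Gluing Lemma trades a subgroup acting locally finitely for commuting multiplication operators. Symmetries of the representation then drive an induction on the rank. We do not use their lemma as stated, but the following analogue for irreducibility. Here $d$ denotes Gelfand–Kirillov dimension over $H$.

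**Proposition 1.3 (Gluing Lemma).** Let $H$ be a closed subgroup of a $p$-adic Lie group $G$. Let $\theta\neq0$ be a smooth $k$-representation of $G$ that is admissible for $H$, let $T$ be a locally nilpotent $H$-endomorphism of $\theta$, and let $e\ge0$. Assume that

- $d(\tau)\le e$ for every proper $G$-subrepresentation $\tau$;
- $d(\tau)\ge e$ for every non-zero $H$-subrepresentation $\tau\subseteq\ker T$;
- $d(\tau)<e$ for every $G$-subrepresentation $\tau$ killed by a power of $T$.

Then $\theta$ is irreducible.

In our application $H$ acts on $\theta$ through a union of representations of finite length, and $T$ is to first order a multiplication operator. After constructing $M$ in Section 2 and proving the lemma in Section 3, we obtain irreducibility in three stages.

- Section 4.1 replaces the action of $K_1$ by multiplication by forms of degree $p+1$. This gives admissibility and the first condition.
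- Section 4.2 treats $\mathrm{SL}_2(\mathbb Q_p)$, using one Fourier transform.
- Section 4.3 glues along $U_{n-1}\times U_1\subset U_n$ and $Sp_{n-2}\times Sp_2\subset Sp_n$.

Section 5 proves supersingularity and the following result, a $p$-adic form of Howe duality for the pair $(U_1,U_n)$.

**Theorem 1.4.** The space $\Pi=\mathrm{Hom}^{\rm cts}_{\mathcal O}(M,E)$ is an admissible unitary Banach representation of $U_n$. Let $n\geq3$, let $E'/E$ be finite and let $\chi:Z\to E'^\times$ be a continuous character. Then the $\chi$-eigenspace of $\Pi\otimes_EE'$ is absolutely topologically irreducible, also for $Sp_n$ when $n$ is even. Its reduction is a form of one of the $\theta_a$.

The closest earlier construction is due to Shin [Shi12]. Building on Mumford's theta groups [Mum66], he attaches Weil representations to polarised abelian schemes in any characteristic, and he suggests a mod $p$ theta correspondence. The idea of using non-étale group schemes to obtain a Weil representation in characteristic $p$ is his, and we expect $\pi$ to be a case of his construction. Our construction is independent and elementary. The new results are admissibility, irreducibility and supersingularity. We make no claim about $\mathrm{GL}_n(F)$.

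## 2 Constructing the Weil Representation

Fix $\delta\in\mathcal O^\times$ with $\bar\delta=-\delta$, and a character $\psi:\mathbb Q_p\to\overline E^\times$ with kernel $\mathbb Z_p$. Then $\langle v,w\rangle=\mathrm{tr}_{E/\mathbb Q_p}(\delta h(v,w))$ is a symplectic form on $V$. *Lattice* will mean $\mathcal O$-lattice.

For even $n$, let $\beta$ be the standard symplectic form on $\mathbb Z_p^n$. The hermitian form $\delta\beta(v,\bar w)$ on $\mathcal O^n$ is unimodular, so it is isomorphic to $h$. This gives the inclusion $Sp_n\subset U_n$.

Let $A$ be the Lubin–Tate formal $\mathcal O$-module with $[-p](X)=P(X):=-pX+X^{p^2}$, and let $P_r$ be the $r$-th iterate of $P$. The group scheme $A[p^r]$ has coordinate ring $\mathcal O[X]/(P_r)$, and $[\zeta](X)=\zeta X$ for $\zeta\in\mu_{p^2-1}$. Fix an $\mathcal O$-linear isomorphism $u\mapsto x(u)$ from $E/\mathcal O$ onto the torsion points of $A$.

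The schemes $A[p^r]$ are flat over $\mathcal O$ with étale generic fibre. Identities between functions on products of them can therefore be tested on $\overline E$-points. The map $p^m:A[p^{r+m}]\to A[p^r]$ is a torsor under $A[p^m]$.

**Lemma 2.1.** There are $e_r\in\mathcal O[X,Y]$ such that
$$e_r(x(u),x(u'))=\psi\big(p^r\,\mathrm{tr}(\delta u\bar u')\big)\qquad(u,u'\in p^{-r}\mathcal O).$$
In $k[X,Y]/(X^{p^2},Y^{p^2})$ we have $e_1=1+c\,(XY^p-X^pY)+(\text{terms of degree}>p+1)$, with $c\ne0$.

*Proof.* The right-hand sides define a perfect pairing on the Tate module of $A$, with values in $\mathbb Z_p(1)$. The Galois group of $E$ acts on the Tate module by the Lubin–Tate character. Its norm is the cyclotomic character, because $N_{E/\mathbb Q_p}(-p)=p^2$. So the pairing is Galois equivariant.

Tate's theorem [Tat67, Theorem 4] says that the Tate module is a fully faithful functor on $p$-divisible groups over $\mathcal O$. Hence the pairing comes from perfect pairings $e_r:A[p^r]\times A[p^r]\to\mu_{p^r}$ over $\mathcal O$.

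We have $e_1(X,0)=e_1(0,Y)=1$, and $e_1(\zeta X,Y)=e_1(X,\zeta^pY)$ for $\zeta\in\mu_{p^2-1}$. So each non-constant monomial $X^iY^j$ in $e_1$, with $i,j<p^2$, has $i,j\geq1$ and $i\equiv pj \pmod{p^2-1}$. Writing $j=j_0+pj_1$ in base $p$, the monomial is $(X^pY)^{j_0}(XY^p)^{j_1}$. Since $e_1(X,Y)e_1(Y,X)=1$, the two coefficients in degree $p+1$ are opposite.

If they vanished in $k$, then $e_1$ would have no term linear in $X$. The non-zero point $\epsilon\in A[p](k[\epsilon]/\epsilon^2)$ would lie in the kernel of the pairing, contradicting perfectness. ∎

For a lattice $\Lambda$ in a finite-dimensional $E$-vector space, let $R(\Lambda)$ be the $\mathcal O$-algebra of functions $\Lambda\to\overline E$ generated by the functions $x(\ell(v))$, where $\ell$ runs over all $E$-linear forms. For example, $R(p^{-r}L)$ is the union over $m$ of the rings
$$\mathcal O[x(v_1/p^m),\dots,x(v_n/p^m)]=\mathcal O(A^n[p^{r+m}]).$$
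Call a function on the whole space *regular* if its restriction to every lattice $\Lambda$ lies in $R(\Lambda)$. Regularity is preserved by pullback along linear maps. By Lemma 2.1, $\psi(\langle v,w\rangle)$ is regular on $V\times V$.

On the space $\mathcal F$ of all functions $V\to\overline E$ define
$$(\rho(w)f)(v)=\psi(\langle v,w\rangle)f(v+w),\qquad\text{so that}\qquad\rho(w)\rho(w')=\psi(\langle w,w'\rangle)\rho(w+w').$$
For a lattice $\Lambda$ contained in its dual, let $\mathcal F^\Lambda$ be the subspace fixed by $\rho(\Lambda)$. Let $M$ be the set of regular functions in $\mathcal F^L$, and write $x_i$ for the function $x(v_i)$.

**Lemma 2.2.** There is $\vartheta\in M$ with $\vartheta(0)=1$, and $M$ is free over $\mathcal O[[x_1,\dots,x_n]]$ on any such element. An element of $M$ vanishes on $p^{-r}L$ if and only if it lies in $\sum_iP_r(x_i)M$.

*Proof.* Let $M_r$ consist of the $f\in R(p^{-r}L)$ satisfying
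$$f(v+l)=\psi(\langle l,v\rangle)f(v)\qquad(l\in L).\tag{2.1}$$
Take $m\ge r$. The factor $\psi(\langle l,v\rangle)=\prod_ie_r(x(l_i/p^r),x(v_i))$ is a $\mathbb G_m$-valued cocycle for the $A^n[p^m]$-torsor $A^n[p^{r+m}]\to A^n[p^r]$. By faithfully flat descent, the solutions of (2.1) in $\mathcal O(A^n[p^{r+m}])$ form an invertible $\mathcal O(A^n[p^r])$-module, which generates the unit ideal of $\mathcal O(A^n[p^{r+m}])$.

Both rings are local. So this module is free, and its generators are the solutions with $f(0)\in\mathcal O^\times$. In particular it does not depend on $m$, and it equals $M_r$.

Restriction $M_{r+1}\to M_r$ takes generators to generators, so it is onto. The claims follow from $M=\varprojlim M_r$. ∎

Next come the Fourier transforms. For self-dual lattices $L_1,L_2$, let $d_{12}=d_{21}$ be the length of the $\mathcal O$-module $L_2/(L_1\cap L_2)$, and put
$$J_{L_2,L_1}=(-p)^{-d_{12}}\sum_{w\in L_2/(L_1\cap L_2)}\rho(w)\ :\ \mathcal F^{L_1}\to\mathcal F^{L_2}.$$
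These are the intertwiners of the classical lattice model [MVW87, Chapter 2]. The next lemma is the well-known splitting of the Weil representation over unramified unitary groups (compare [Gér77]), and we include a proof.

**Lemma 2.3.** $J_{L_3,L_2}J_{L_2,L_1}=J_{L_3,L_1}$.

*Proof.* Let $\Lambda=L_1\cap L_2\cap L_3$ and $N=[L_i:\Lambda]$. The operators $\rho(w)$, for $w\in\Lambda^\vee/\Lambda$, make $\mathcal F^\Lambda$ a module over a twisted group algebra of $\Lambda^\vee/\Lambda$. As $p$ is odd, this is an algebra of $N\times N$ matrices. The trace of $\rho(w)$ is $N$ for $w=0$ and zero otherwise.

The average $\varepsilon_i$ of $\rho$ over $L_i/\Lambda$ is thus an idempotent of rank one, and $\mathrm{tr}(\varepsilon_i\varepsilon_j)=p^{-2d_{ij}}$. On $\mathcal F^{L_i}$ we have $J_{L_j,L_i}=(-p)^{d_{ij}}\varepsilon_j$. Moreover
$$\mathrm{tr}(\varepsilon_1\varepsilon_3\varepsilon_2)=N^{-2}\Gamma,\qquad\Gamma=\sum\psi(\langle w_1,w_3\rangle),$$
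where the sum is over $w_i\in L_i/\Lambda$ with $w_1+w_2+w_3=0$.

Scaling the $w_i$ by $\lambda\in\mathcal O^\times$ multiplies $\langle w_1,w_3\rangle$ by $\lambda\bar\lambda$. Every element of $\mathbb Z_p^\times$ is a norm, so $\Gamma$ is Galois invariant and lies in $\mathbb Z$. The group $\mu_{p+1}$ acts freely on the non-zero triples and preserves the summands, so $\Gamma\equiv1\pmod{p+1}$.

Reversing the order of the idempotents replaces $\psi$ by $\psi^{-1}$, so it leaves the trace unchanged. For idempotents of rank one,
$$\mathrm{tr}(\varepsilon_1\varepsilon_3\varepsilon_2)\,\mathrm{tr}(\varepsilon_2\varepsilon_3\varepsilon_1)=\prod_{i<j}\mathrm{tr}(\varepsilon_i\varepsilon_j).$$
Hence $N^{-2}\Gamma=\pm p^{-D}$, where $D=d_{12}+d_{23}+d_{13}$. The congruence forces $N^{-2}\Gamma=(-p)^{-D}$.

It follows that $J_{L_1,L_3}J_{L_3,L_2}J_{L_2,L_1}=(-p)^D\varepsilon_1\varepsilon_3\varepsilon_2\varepsilon_1$ is the identity of $\mathcal F^{L_1}$. The case $L_3=L_1$ shows that $J_{L_1,L_2}$ and $J_{L_2,L_1}$ are inverse, and the lemma follows. ∎

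Although it has a denominator, the Fourier transform is integral on regular functions.

**Lemma 2.4.** If $f\in\mathcal F^{L_1}$ is regular, then so is $J_{L_2,L_1}f$.

*Proof.* Choose a basis of $L_2$ in which $L_1\cap L_2=\bigoplus p^{a_i}\mathcal O$, so that $\sum a_i=d_{12}$. Let $w_i$ be the coordinates in this basis, and let $\Lambda\supseteq L_2$ be a lattice.

The function $(v,w)\mapsto(\rho(w)f)(v)$ lies in $R(\Lambda\times L_2)$, and it is unchanged when $w$ is translated by $L_1\cap L_2$. By descent it is a polynomial in the functions $x(w_i/p^{a_i})$, with coefficients in $R(\Lambda)$.

It therefore suffices to show that the power sums $s_j$ of the roots of $P_a$ lie in $p^a\mathcal O$. The polynomial $P'$ is divisible by $p$, so $P_a'$ is divisible by $p^a$ by the chain rule. Now use the identity $P_a'/P_a=\sum_{j\ge0}s_jX^{-j-1}$ in $\mathcal O((X^{-1}))$. ∎

**Proposition 2.5 (Weil Representation).** The formula
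$$\omega(g)f=J_{L,gL}(f\circ g^{-1})\tag{2.2}$$
defines an action of $U_n$ on $M$ by continuous $\mathcal O$-linear maps. The group $K$ acts by $f\mapsto f\circ g^{-1}$, through a finite quotient on each $M_r$. If $(V,L)$ is an orthogonal sum of $(V',L')$ and $(V'',L'')$, then $M=M'\widehat\otimes M''$ as modules for $U(V')\times U(V'')$.

*Proof.* The map $f\mapsto f\circ g^{-1}$ preserves regularity and conjugates $\rho(w)$ to $\rho(gw)$. So (2.2) is an action on $M$ by Lemmas 2.3 and 2.4. It is continuous, since the restriction of $\omega(g)f$ to a lattice depends only on the restriction of $f$ to a larger one.

By (2.1), an element of $K$ congruent to $1$ modulo $p^{2r}$ acts trivially on $M_r$. For the last claim, take $\vartheta=\vartheta'\vartheta''$ and note that the sums defining $J$ factor. ∎

In particular $\pi$ is smooth. The evaluations at points of $V$ span the classical Weil representation, in its lattice model. Thus $\Pi$ is a completion of that representation, after extension of scalars.

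## 3 A Gluing Lemma for Irreducibility

Let $H_1$ be a uniform open subgroup of $H$, and let $\mathfrak n$ be the maximal ideal of $k[[H_1]]$. The graded ring of $k[[H_1]]$ is a polynomial ring. A smooth representation $\tau$ of $H$ is admissible if and only if its dual $\tau^\vee$ is finitely generated over $k[[H_1]]$. In that case $\dim_k\tau^\vee/\mathfrak n^j\tau^\vee$ is a polynomial in $j$ for large $j$, and $d(\tau)$ is its degree. We set $d(0)=-\infty$.

We use two standard consequences of the theory of good filtrations [LvO96]. In a short exact sequence, the dimension of the middle term is the larger of the other two. On representations of dimension at most $e$, the multiplicity ($e!$ times the coefficient of $j^e$) is additive, takes values in $\mathbb N_0$, and vanishes exactly when the dimension is less than $e$.

*Proof of Proposition 1.3.* Suppose that $\tau$ is a non-zero proper $G$-subrepresentation, so that $d(\tau)\le e$. The $H$-subrepresentations $\tau_j=\tau\cap\ker T^j$ exhaust $\tau$, and $T^j$ embeds $\tau_{j+1}/\tau_j$ into $\ker T$. Note that $\tau$ need not be stable under $T$.

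By the second condition, each non-zero quotient $\tau_{j+1}/\tau_j$ has dimension $e$, and so contributes at least $1$ to the multiplicity of $\tau$. At least one of these quotients is non-zero, so $d(\tau)=e$. Only finitely many are non-zero, so a power of $T$ kills $\tau$. This contradicts the third condition. ∎

## 4 Irreducibility of the Weil Representation

Write $\overline M=\pi^\vee=k[[x_1,\dots,x_n]]\vartheta$, and filter it by the powers of $\mathfrak m=(x_1,\dots,x_n)$. Then $\mathrm{gr}\,\overline M=k[x]$ is the ring of polynomial functions on $L\otimes_{\mathcal O}k$. Any basis of $L$ gives coordinates $x_i$. We use an orthonormal basis for unitary groups, and a symplectic basis of $\mathbb Z_p^n$ for symplectic groups.

Extend $h$ to $L\otimes_{\mathcal O}k$, linearly in the first variable and $p$-semilinearly in the second. Put $q=h(x,x)$, which is $\sum x_i^{p+1}$ in orthonormal coordinates.

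### 4.1 The Multiplication Operators

**Proposition 4.1.** The group $K$ preserves the filtration of $\overline M$ and acts on $k[x]$ by linear substitutions. Let $g\in K_1$ and write $g^{-1}=1+pX$. Then $g-1$ raises the filtration degree by $p+1$, and it acts on $k[x]$ as multiplication by
$$Q_g=2c\,h(Xx,x).$$

*Proof.* For $g\in K$ write $\omega(g)\vartheta=c_g\vartheta$, so that $c_g(0)=1$. Then
$$\omega(g)(F\vartheta)=c_g\,F([g^{-1}]x)\,\vartheta,$$
where $[g^{-1}]$ is the automorphism of $A^n$ defined by $g^{-1}$. This proves the first claim.

Let $g\in K_1$, and use an orthonormal basis. For $v\in p^{-1}L$, the vector $pXv$ lies in $L$. So (2.1) gives
$$c_g(v)=\psi(\langle pXv,v\rangle)=\prod_ie_1\big(x((Xv)_i),x(v_i)\big).$$
By Lemma 2.2, this determines $c_g$ in $k[[x]]$ modulo $\mathfrak m^{p^2}$. By Lemma 2.1, $c_g-1$ is congruent modulo $\mathfrak m^{p+2}$ to
$$c\sum_{i,j}\big(X_{ij}x_jx_i^p-X_{ij}^px_j^px_i\big).$$
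As $g$ is unitary, $X_{ij}^p=-X_{ji}$ in $k$. So this expression is $Q_g$.

Finally, $[g^{-1}]x\equiv x$ modulo $\mathfrak m^{p^2}$ in $k[[x]]$. Hence $F([g^{-1}]x)-F(x)\in\mathfrak m^{j+p^2-1}$ for $F\in\mathfrak m^j$, and $p^2-1>p+1$. ∎

Let $H$ be one of the groups $U_n$, $Sp_n$, $U_{n-1}\times U_1$ and $Sp_{n-2}\times Sp_2$. Put $H_1=H\cap K_1$, a uniform group, and let $S_H\subseteq k[x]$ be the subalgebra generated by the $Q_g$ with $g\in H_1$.

For $H=U_n$, the reduction of $X$ runs over all skew-hermitian matrices. These span $M_n(k)$, so $S_H=k[x_ix_j^p]$. For $H=Sp_n$ we have $h(Xx,x)=\delta\beta(Xx,x^{(p)})$, where $x^{(p)}=(x_i^p)_i$. Here $\beta(X\cdot,\cdot)$ runs over all symmetric bilinear forms over $\mathbb F_p$, so $S_H=k[x_ix_j^p+x_jx_i^p]$. In all four cases $S_H$ contains every $x_i^{p+1}$, and so $k[x]$ is finite over $S_H$.

For a subspace $\tau\subseteq\pi$, let $I(\tau)\subseteq k[x]$ be the span of the leading forms of the elements of $\tau^\perp\subseteq\overline M$. Thus $\mathrm{gr}\,\tau^\vee=k[x]/I(\tau)$.

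**Corollary 4.2.** Let $H$ be as above.

1. $\pi$ is admissible for $H$.
2. If $\tau\subseteq\pi$ is $H_1$-stable, then $I(\tau)$ is an $S_H$-module, and $d(\tau)$ is the degree of growth of the dimension of $k[x]/I(\tau)$ in degrees at most $j$. In particular $d(\tau)$ is the same for all the groups $H$ for which it is defined.
3. $\mathrm{gr}\,\theta_a^\vee=B_a$, the part of $B=k[x]/(q)$ in degrees congruent to $a$ modulo $p+1$. Hence $d(\theta_a)=n-1$.

*Proof.* By Proposition 4.1 and successive approximation, lifts of homogeneous generators of $k[x]$ over $S_H$ generate $\overline M$ over $k[[H_1]]$. If these generators have degree at most $C$, the same argument gives
$$\mathfrak m^{(p+1)j+C}\,\overline M\subseteq\mathfrak n^j\overline M\subseteq\mathfrak m^{(p+1)j}\,\overline M.$$
This proves (1) and (2).

We have $Z=\mu_{p+1}\times(Z\cap K_1)$. If $z$ is a topological generator of $Z\cap K_1$, then $Q_z$ is a non-zero multiple of $q$. As $q$ is not a zero divisor, $z-1$ is injective on $\overline M$ and $\mathrm{gr}(\overline M/(z-1)\overline M)=B$. An element $\zeta\in\mu_{p+1}$ acts in degree $j$ by $\zeta^{-j}$, and (3) follows. ∎

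**Lemma 4.3.** Let $n\ge3$, and let $G$ be $U_n$ or $Sp_n$. Every proper $G_1$-subrepresentation $\tau$ of $\theta_a$ has $d(\tau)\le n-2$.

*Proof.* The Fermat hypersurface $q=0$ in $\mathbb P^{n-1}$ is smooth of positive dimension, so $B$ is a domain. Let $\mathcal K$ be the fraction field of the image of $S_G$ in $B$, and let $u=x_j/x_1$. Then $\mathcal K$ contains $x_1^{p+1}$, $\alpha=u+u^p$ and $\gamma=u^{p+1}$.

Suppose that $u\notin\mathcal K$. Its minimal polynomial is then $Y^2-\alpha Y+\gamma=(Y-u)(Y-u^p)$, which must divide $Y^p+Y-\alpha$. Substituting $Y=u^p$ gives $u^{p^2}=u$. So $u\in k$, a contradiction.

Thus $B_a\subseteq\mathcal Kx_1^a$ is torsion-free of rank one over the image of $S_G$. Since $\tau\ne\theta_a$, the module $\mathrm{gr}\,\tau^\vee$ is a proper quotient of $B_a$. It therefore has smaller dimension. ∎

### 4.2 The Group $\mathrm{SL}_2(\mathbb Q_p)$

**Proposition 4.4.** For $n=2$, each $\theta_a$ is irreducible as a representation of $Sp_2=\mathrm{SL}_2(\mathbb Q_p)$.

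*Proof.* Let $\tau\subsetneq\theta_a$ be a subrepresentation.

**Step 1:** $\tau$ is finite-dimensional.

Up to a scalar, $q=x_1x_2^p-x_2x_1^p$. This is a product of $p+1$ linear forms $\ell$, which define the $\mathbb F_p$-rational lines in $k^2$. Each $\ell^{p+1}$ lies in $S_{Sp_2}$.

The image $I$ of $I(\tau)$ in $B_a$ is non-zero and stable under $\mathrm{SL}_2(\mathbb F_p)$, which permutes the lines transitively. So for each line, $I$ contains a form that does not vanish on it. Multiplying by suitable elements $\ell^{p+1}$, we obtain forms in $I$ of every large degree congruent to $a$ that are non-zero on this line only. Hence $I$ has finite codimension in $B_a$.

**Step 2:** $\tau=0$.

The kernel of the action on $\tau$ is an open normal subgroup, so it is all of $\mathrm{SL}_2(\mathbb Q_p)$. Thus any $\lambda\in\tau$ is an invariant functional on $M$. It factors through $M_r$ for some $r\geq1$.

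Let $t=\mathrm{diag}(p,p^{-1})$. In symplectic coordinates, (2.2) reads
$$(\omega(t^r)f)(v)=(-p)^{-r}\sum_{b\in\mathcal O/p^r}\psi(\langle v,(b,0)\rangle)\,f\big(p^{-r}(v_1+b),\,p^rv_2\big).$$
For $v\in p^{-r}L$ we have $x(p^rv_2)=0$. So $\omega(t^r)(x_2M)$ vanishes on $p^{-r}L$, and $\lambda(x_2M)=0$. Applying a Weyl element gives $\lambda(x_1M)=0$. Hence $\lambda$ is a multiple of $f\mapsto f(0)\bmod p$.

Now take $f=x_1^{p^2-1}\vartheta$, so that $f(0)=0$. The non-zero roots of $P$ satisfy $X^{p^2-1}=p$. Every value of $\vartheta$ is congruent to $\vartheta(0)=1$ modulo the maximal ideal of $\mathcal O_{\overline E}$. Therefore, modulo that ideal,
$$(\omega(t)f)(0)=-\sum_{0\ne b\in\mathcal O/p}\vartheta(b/p,0)\equiv-(p^2-1)\equiv1.$$
Invariance under $t$ now forces $\lambda=0$. ∎

### 4.3 Gluing by Induction on the Rank

**Theorem 4.5.** For $n\ge2$, each $\theta_a$ is irreducible for $U_n$, and for $Sp_n$ when $n$ is even.

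*Proof.* The case $n=2$ is Proposition 4.4. Let $n\ge3$, and write $V=V'\oplus V''$ according to one of the following cases:
$$G=U_n,\quad H=U_{n-1}\times U_1\qquad\text{or}\qquad G=Sp_n,\quad H=Sp_{n-2}\times Sp_2.$$
Let $z''$ be a topological generator of the pro-$p$ part of the centre of $U(V'')$. It commutes with $H$ and with $Z$. Since $\pi$ is smooth, $T=z''-1$ is a locally nilpotent $H$-endomorphism of $\theta_a$.

We check the conditions of Proposition 1.3 with $e=n-2$. By Corollary 4.2, $\theta_a$ is admissible for $H$, and dimensions over $G$ and over $H$ agree.

- The first condition is Lemma 4.3.

- By Proposition 2.5 we have $\pi=\pi'\otimes\pi''$. Hence
$$\ker T=\bigoplus_{b+b'\equiv a\ (\mathrm{mod}\ p+1)}\theta'_b\otimes\theta''_{b'}.$$
The factors are irreducible by induction, except when $\dim V''=1$, where $\theta''_{b'}$ is a character by Corollary 4.2(3). They are admissible and $k$ is algebraically closed, so their endomorphisms are scalars. Each summand is thus irreducible for $H$. Its dimension is $(\dim V'-1)+(\dim V''-1)=e$, which gives the second condition.

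- Let $\tau$ be a $G$-subrepresentation killed by $T^j$, and let $q''$ be the form $h(x,x)$ of $V''$. Then $\tau^\perp\supseteq(z''-1)^j\overline M$, so $I(\tau)\supseteq(q'')^jk[x]$ by Proposition 4.1. Now $I(\tau)$ is stable under $G\cap K$. So it contains the ideal generated by the $j$-th powers of all the translates of $q''$, and $d(\tau)$ is at most the dimension of their common zero set.

  For $G=U_n$, the translates include every $x_i^{p+1}$. So $d(\tau)\le0<e$.

  For $G=Sp_n$, the translates are, up to a scalar, the forms $\ell_1\ell_2^p-\ell_2\ell_1^p$, where $\ell_1,\ell_2$ are $\mathbb F_p$-rational linear forms with symplectic pairing $1$. The corresponding elements $\ell_1\wedge\ell_2$ span the exterior square. So the common zeros satisfy $x\wedge x^{(p)}=0$, and they form finitely many lines. As $n\ge4$, we get $d(\tau)\le1<e$.

Proposition 1.3 shows that $\theta_a$ is irreducible. ∎

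## 5 Supersingularity and Lifts to Characteristic Zero

Let $n\ge3$, and let $G$ be $U_n$ or $Sp_n$. We use the classification in [AHHV17]. Every irreducible admissible $k$-representation of $G$ has the form
$$\mathrm{Ind}_{\mathcal P(\sigma)}^G\big(e(\sigma)\otimes\mathrm{St}_{\mathcal Q}^{\mathcal P(\sigma)}\big).$$
Here $\mathcal P\subseteq\mathcal Q\subseteq\mathcal P(\sigma)$ are standard parabolic subgroups, and $\sigma$ is an irreducible admissible supersingular representation of the Levi subgroup of $\mathcal P$. The representation $e(\sigma)$ extends $\sigma$ to $\mathcal P(\sigma)$ and is trivial on the unipotent radical of $\mathcal P$. The generalised Steinberg representation $\mathrm{St}_{\mathcal Q}^{\mathcal P(\sigma)}$ is the quotient of $C^\infty(\mathcal Q\backslash\mathcal P(\sigma),k)$ by the functions coming from larger parabolic subgroups. The representation displayed is supersingular exactly when $\mathcal P=G$.

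**Lemma 5.1.** Let $\theta$ be an infinite-dimensional irreducible admissible representation of $G$, all of whose proper $G_1$-subrepresentations have dimension less than $d(\theta)$. Then $\theta$ is supersingular.

*Proof.* Suppose that $\mathcal P\ne G$. For any proper parabolic subgroup $\mathcal Q'$, the group $G_1$ has at least two orbits on $\mathcal Q'\backslash G$, since these orbits are the $\mathbb F_p$-points of a flag variety.

If $\mathcal P(\sigma)\neq G$, then $\theta$ is a finite direct sum of proper $G_1$-subrepresentations, one for each orbit. One of them has dimension $d(\theta)$, a contradiction.

If $\mathcal P(\sigma)=G$, then $e(\sigma)$ is trivial on the normal closure of a non-trivial unipotent radical, which is the derived group. So $e(\sigma)$ is a character, and $\mathcal Q\ne G$ because $\theta$ is infinite-dimensional.

The space $C^\infty(\mathcal Q\backslash G,k)$ is a direct sum of at least two $G_1$-subrepresentations, each of dimension $\dim\mathcal Q\backslash G$. As a representation of $G_1$, $\theta$ is its quotient by a subrepresentation of smaller dimension. So the image of one summand has dimension $d(\theta)$, and so does the quotient of $\theta$ by that image. This is again a contradiction. ∎

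*Proof of Theorem 1.2.* Corollary 4.2 gives admissibility, the dimension and the filtration. Irreducibility is Theorem 4.5. Supersingularity follows from Lemmas 4.3 and 5.1. ∎

*Proof of Theorem 1.4.* By Corollary 4.2 and Nakayama's lemma, the compact $\mathcal O$-flat module $M$ is finitely generated over $\mathcal O[[G_1]]$. Under the duality of [ST02], such modules correspond to admissible Banach representations. The unit ball of $\Pi$ is stable under $U_n$, so $\Pi$ is unitary.

Let $\mathcal O'$ be the ring of integers of $E'$, with uniformiser $\varpi$. The reduction of $\chi$ is $s\mapsto(s\bmod p)^a$ for some $a$. Let $M'$ be the summand of $M\otimes_{\mathcal O}\mathcal O'$ on which $\mu_{p+1}$ acts by $\chi^{-1}$. The $\chi$-eigenspace is dual to
$$M_\chi=M'/(z-\chi(z)^{-1})M'.$$
Since $z-1$ is injective on $\overline M$, the module $M_\chi$ has no $\varpi$-torsion. Hence the reduction of the unit ball of the eigenspace is dual to $M_\chi/\varpi M_\chi$, and it becomes $\theta_a$ over $k$.

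The unit ball of a non-zero closed $G$-stable subspace has non-zero image in this reduction. By Theorem 4.5 the image is everything, and by completeness the subspace is the whole eigenspace. The argument applies over every finite extension of $E'$. ∎
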